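# Survival in the bullet process with continuous speeds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bullets are fired with i.i.d. speeds and annihilate in pairs when they meet. We prove that the first bullet survives with positive probability for a large class of continuous speed laws, and we obtain the conjectured phase transition when the density vanishes to high order at both ends. We also construct a continuous law for which every bullet is destroyed. The proof carries the cyclic-shift and Poisson description of concave majorants, due to Abramson and Pitman, over to ballistic annihilation.

## 1. Introduction

A gun fires bullets along a half-line. The speeds are i.i.d., and the delays between shots are i.i.d., positive and independent of the speeds. Two bullets that meet annihilate. We assume that the delays have moments of all orders, which includes unit and exponential delays.

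Let $v_c$ be the infimum of the speeds at which the first bullet survives with positive probability. Wilson's *bullet problem*, posed for uniform speeds on $[0,1]$, asks whether $v_c$ is below the top speed. It is conjectured that $v_c$ lies strictly inside the range of speeds [3, 4, 5].

**Previous results.**

- Dygert, Kinzel, Junge, Raymond, Slivken and Zhu [3] proved the transition for speeds uniform on a finite set. Haslegrave, Sidoravicius and Tournier [4] solved the symmetric three-speed model.
- Meisel [5] characterized $v_c$ pathwise, and showed that infinitely many bullets survive for finitely supported laws.
- For symmetric one-sided ballistic annihilation, Sidoravicius and Tournier [7] proved that particles with positive velocity die. They left survival open.
- Broutin and Marckert [2] proved that the law of the number of survivors among $n$ bullets is the same for all atomless speed laws.

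To my knowledge, neither survival of the first bullet nor extinction of all bullets had been proved for any atomless speed law. We show that both occur.

**Theorem 1.** There is an absolute constant $\gamma$ with the following property. Suppose the speeds have a density $f_{\rm sp}$ on $[v_{\min},v_{\max}]\subset(0,\infty)$, with $\int\log f_{\rm sp}>-\infty$ and
$$f_{\rm sp}(v)\sim A\,(v_{\max}-v)^k\qquad(v\uparrow v_{\max})$$
for some $A>0$ and $k\ge\gamma$. Then $v_c<v_{\max}$, so the first bullet survives with positive probability. If the density also vanishes in this way at $v_{\min}$, then $v_{\min}<v_c<v_{\max}$.

**Theorem 2.** For each delay law there is a speed density, bounded below on $[v_{\min},v_{\max}]$, for which almost surely every bullet is annihilated.

Thus the universality found in [2] does not extend to infinitely many bullets. Theorem 1 covers laws arbitrarily close in total variation to any given absolutely continuous law. It does **not** cover the uniform law itself, which remains open, and our $\gamma$ is very large.

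**Normalization.** A bullet fired at time $x$ with speed $v$ reaches distance $t$ at time $x+t/v$. Exchange space and time, as in [3, 7], and apply an affine map. We obtain particles on a half-line with i.i.d. gaps and i.i.d. velocities of law $\mu$ on $[0,1]$. The first bullet is the leftmost particle, and the top speed becomes velocity $0$.

Let $f$ and $F$ be the density and distribution function of $\mu$. The hypotheses of Theorem 1 give, for some $\bar w\in(0,1]$,
$$\int_0^1\log f>-\infty,\qquad f(w)=O(w^\gamma)\ \ (w\downarrow0),\qquad F(w)/w^\gamma\text{ is nondecreasing on }(0,\bar w].\tag{H}$$
Outside Section 8, $\mu$ is atomless, and we ignore ties, which have measure zero.

**Method.** Building on Spitzer [8], Abramson and Pitman [1] use cyclic shifts to cut a random walk into blocks ordered by slope. For a walk of geometric length, the blocks form a Poisson process. Our starting point is the following analogue.

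**Theorem 3.** Let $\mu$ be atomless, and use $n$ particles with probability $(1-q)q^n$. The velocities of the survivors form a Poisson process with intensity $\sum_{n\text{ odd}}q^n\nu_n/n$, where $\nu_n$ is the law of the velocity of the unique survivor among $n$ particles on a circle.

This refines the Broutin–Marckert theorem for i.i.d. delays. The factorization behind it also holds at finite times, and that version drives the proof of Theorem 1.

## 2. Factorization

A *word* $\omega=(x_0,w_1,x_1,\dots,w_n,x_n)$, $n\ge0$, is a list of gaps and velocities. It occupies $[0,|\omega|]$, where $|\omega|=\sum x_i$, and particle $i$ starts at $x_0+\dots+x_{i-1}$. Let $W$ be the sum over $n$ of the product laws.

Let $\tau(\omega)\in[0,\infty]$ be the time by which all particles of $\omega$ have annihilated. If $\tau<\infty$, each colliding pair bounds a *triangle* in space-time. A gap is *exposed* if it lies in the base of no triangle. The *$u$-ray from $x$* is $\{(x+ut,t):t\ge0\}$.

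Let $\mathcal K_t(u,v)$ be the set of words with $\tau\le t$ whose triangles lie between the $u$-ray from $0$ and the $v$-ray from $|\omega|$, these rays not having met by time $t$. These are exactly the words that can separate consecutive particles, of velocities $u$ and $v$, that are alive at time $t$. Such nearest-neighbour kernels go back to Piasecki [6]. Put
$$K_t(u,v)=W(\mathcal K_t(u,v)),\quad Z_t=K_t(0,1),\quad B_t(w)=K_t(0,w),\quad M_t(w)=K_t(w,w),$$
$$N_t=\log Z_t,\qquad \phi_t(dw)=M_t(w)\mu(dw),\qquad \phi_t(w)=\phi_t[0,w].$$
Then $M_t\le B_t\le Z_t=W(\tau\le t)$. All three are continuous and nondecreasing in $t$, and $B_t(w)$ is nondecreasing in $w$.

**Lemma 1.** For $t\ge1$ we have $W(n\text{ particles},\ \tau\le t)\le2e^{-n/(C_1t)}$, where $C_1$ depends only on the gap law.

*Proof.* Choose $m=O(t)$ so that $m$ gaps sum to more than $t$ with probability at least $3/4$. Consider the number of pairs that straddle a given gap and collide by time $t$. Velocities lie in $[0,1]$, so if the $m$ gaps on each side sum to more than $t$, this number is determined by the window of $2m$ particles around the gap.

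Hence, for some $j\in\{0,1\}$, a window certifies with probability at least $1/4$ that the number has parity $j$. If $\tau\le t$, the number for the gap $x_i$ has the parity of $i$. Now use $\lfloor n/(2m+2)\rfloor$ disjoint windows centred at indices $i\not\equiv j\pmod 2$. ∎

So $Z_t<\infty$. Let $\mathbb P_t$ be $W$ conditioned on $\tau\le t$. For a word with $\tau<\infty$, define two cuts:

- $\xi(u)$ is the smallest left endpoint $x$ of an exposed gap such that all triangles based to the right of that gap lie to the right of the $u$-ray from $x$.
- $\zeta(v)$ is the largest right endpoint $x$ of an exposed gap such that all triangles based to the left of that gap lie to the left of the $v$-ray from $x$.

Both are nondecreasing functions. Let $\mathcal P_t(u)$ be the set of words with $\tau\le t$ whose cut $\xi(u)$ is at the last gap. Let $\mathcal Q_t(v)$ be the set of those whose cut $\zeta(v)$ is at the first gap. Write $P_t(u)$ and $Q_t(v)$ for their weights, and note that $P_t(0)=Q_t(1)=1$.

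We *glue* words $\omega^-,\omega^0,\omega^+$ by concatenating them after erasing the last gap of $\omega^-$ and the first gap of $\omega^+$.

**Lemma 2.** The words with $\tau\le t$ and $\xi(u)+ut<\zeta(v)+vt$ are exactly the gluings of $\omega^-\in\mathcal P_t(u)$, $\omega^0\in\mathcal K_t(u,v)$ and $\omega^+\in\mathcal Q_t(v)$, and $\omega^0$ occupies $[\xi(u),\zeta(v)]$. The inequality always holds if $u\le v$. Consequently
$$K_t(u,v)=\frac{Z_t\,G_t(u,v)}{P_t(u)Q_t(v)},\qquad G_t(u,v):=\mathbb P_t\big(\xi(u)+ut<\zeta(v)+vt\big),\tag1$$
and $G_t(u,v)=1$ for $u\le v$.

*Proof.* We first claim that the triangles based to the left of $x=\xi(u)$ lie to the left of the $u$-ray from $x$. Shear so that this ray is vertical, and suppose an outermost such triangle $\Delta$ has its apex to the right of $x$. Let $x'$ be the left endpoint of the gap just before $\Delta$.

Then $\Delta$ lies to the right of $x'$. So does every triangle based between $\Delta$ and $x$, since it cannot cross the right side of $\Delta$. So do the triangles based beyond $x$. This contradicts the minimality of $x$ and proves the claim. The mirror statement holds for $\zeta(v)$.

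If $u\le v$, the claim shows that the gap at $\xi(u)$ qualifies in the definition of $\zeta(v)$. This gives the inequality.

In a gluing, the two rays keep the three parts apart until time $t$, so the parts evolve separately. A gap of $\omega^-$ qualifies for $\xi(u)$ in the whole word exactly when it qualifies in $\omega^-$, and likewise for $\omega^+$ and $\zeta(v)$. So cutting at $\xi(u)$ and $\zeta(v)$ is inverse to gluing, up to the erased gaps. These play no role and integrate to $1$. ∎

We use cyclic shifts in the following form. Place $n$ particles and $n$ i.i.d. gaps on a circle. If a rule that commutes with rotations selects at most one particle, then
$$\mathbb P(\text{particle 1 is selected})=\tfrac1n\,\mathbb P(\text{some particle is selected}).\tag2$$

*Proof of Theorem 3.* Give each particle an extra weight $q$, and take $t=\infty$ in Lemma 2 for $u\le v$. The survivors have increasing velocities. By (1), the configurations with survivors $w_1<\dots<w_k$ have weight
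$$K(0,w_1)K(w_1,w_2)\cdots K(w_k,1)\prod_i q\,\mu(dw_i)=Z\prod_i qM(w_i)\mu(dw_i).$$
This describes a Poisson process with intensity $qM\mu$. Cutting a circle at its survivor and using (2) gives $qM\mu=\sum_{n\text{ odd}}q^n\nu_n/n$. ∎

Summing these weights gives $Z=(1-q^2)^{-1/2}$. So $n$ particles all annihilate with probability at most $n^{-1/2}$. Together with Lemma 1, this yields
$$N_T\le(\tfrac12+o(1))\log T.\tag3$$

## 3. Decomposition at the last collision

A *mark* is a triple $(a,b,t)$ with $a>b$. We always write $d=(a-b)t$. Define
$$\mathcal C(da,db,dt)=\mu(da)\mu(db)\,W(\text{particles }a,b\text{ placed at the two ends of }\omega\text{ collide in }dt),$$
$$\mathcal N(da,db,dt)=K_t(b,a)\,\mathcal C(da,db,dt).$$
Splitting a word at its last collision gives $dK_t(u,v)=\int K_t(u,a)K_t(b,v)\,d\mathcal C$ for $u\le v$. By (1),
$$d\log K_t(u,v)=\int G_t(u,a)G_t(b,v)\,\mathcal N(da,db,dt)\qquad(u\le v).\tag4$$
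In particular, $N_T$ is the total mass of the marks with $t\le T$, and $d\log B_t(v)\le dN_t$.

Given a mark, take independent words $\omega',\omega$ of law $\mathbb P_t$. Form $\tilde\omega$ by concatenating:

1. the part of $\omega'$ before $\zeta'(a)$;
2. a triangle with sides $a,b$ and base $d$;
3. the part of $\omega$ after $\xi(b)$.

Write $E$ for expectation over $(\omega,\omega')$, and put $\mathcal N_T[X]=\int_{t\le T}E[X]\,d\mathcal N$. By Lemma 2, for any nonnegative function $\Psi$ of a word that ignores the interiors of its outermost triangles,
$$\int_{0<\tau\le T}\Psi\,dW=\mathcal N_T[Z_t\,\Psi(\tilde\omega)].\tag5$$

For a word with $\tau\le t$, put
$$L_v=\zeta(v),\qquad \sigma_v=\sup\{u\le1:\xi(u)+ut<\zeta(v)+vt\}\ \ge v.$$
Both are nondecreasing in $v$, and $\sigma_v$ is nonincreasing in $t$. Up to ties, $G_t(u,v)=\mathbb P_t(\sigma_v>u)$. Also
$$L_v\ge(\sigma_v-v)t.\tag6$$
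Given a mark, write $L'=L_a(\omega')$ and $\sigma'=\sigma_a(\omega')$.

**Lemma 3.** We have $\tilde\xi(u)=\xi'(u)$ for $u<\sigma'$, and $\tilde\xi(u)=L'+d+\xi(u)-\xi(b)$ for $u>\sigma'$. Moreover:

- if $\sigma_v>b$, then $\tilde L_v\le L_v+d+L'$ and $\tilde\sigma_v=\max(\sigma_v,\sigma')$;
- if $\sigma_v<b$, then $(\tilde L_v,\tilde\sigma_v)=(L_v(\omega'),\sigma_v(\omega'))$.

*Proof.* A $u$-ray from the left piece passes to the left of the new triangle exactly when it is to the left of the apex at time $t$. It then also passes to the left of the right piece, and of the discarded part of $\omega'$. So the cut $\tilde\xi(u)$ is $\xi'(u)$ when $u<\sigma'$, and is otherwise the copy of $\xi(u)$ in the right piece.

Symmetrically, $\tilde\zeta(v)$ is the copy of $\zeta(v)$ when $\sigma_v>b$, and its ray is then to the right of the apex at time $t$. Otherwise it is $\zeta'(v)$, and its ray is to the left of the apex. Comparing the rays at time $t$ gives the formulas for $\tilde\sigma_v$. ∎

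For $a>b$, let $\tau_{ab}=(\zeta(b)-\xi(a))/(a-b)$. When positive, this is the time at which $\sigma_b$ passes $a$. We claim that
$$\mathcal N(da,db,dt)=\phi_t(da)\phi_t(db)\,Z_t^{-1}\,W(\tau<\tau_{ab}\in dt),\tag7$$
$$\mathcal N(da,db,dt)=\mu(da)\phi_t(db)\,W(\omega\in\mathcal K_t(a,a),\ \tau_{ab}\in dt).\tag8$$
Indeed, Lemma 2, applied just before time $t$, gives $\mu(da)\mu(db)W(\tau<\tau_{ab}\in dt)=P_t(a)Q_t(b)\,d\mathcal C$. By (1), this is (7).

Now require also $\omega\in\mathcal K_t(a,a)$. Then the prefix has no particles, and the suffix has $\zeta(a)$ at its right end. Since $\zeta(b)$ is determined by the part of a word before $\zeta(a)$, these suffixes have weight $Q_t(b)/Q_t(a)$. This gives (8).

## 4. Estimates on the marks

In Sections 4–7 we assume (H). The letter $C$ denotes absolute constants, and $T$ is large in terms of $\mu$ and the gap law.

Let $S_t(w)$ be the probability that a particle of velocity $w$, followed by an infinite i.i.d. sequence, is alive at time $t$.

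**Lemma 4.**

(a) $G_t(u,v)\le e^{1-\phi_t[v,u]}$ for $v<u$. Hence $\mathbb E_t\,e^{\phi_t[v,\sigma_v]/2}\le C$.

(b) $1-S_t(w)\le F(w)M_t(w)$.

(c) $(e^{\phi_t(w)}-1)/F(w)$ is nondecreasing in $w$.

*Proof.* We drop $t$ from the notation. Long runs of increasing velocities show that $S(w)>0$ for $w<1$, and that infinitely many particles are alive at time $t$. Decomposing at the next living particle gives $S(w)=\int K(w,v)S(v)\mu(dv)$.

In an i.i.d. sequence, the velocity of the leftmost living particle has law $\nu=BS\mu$. So (1) gives
$$\nu(dw)=\phi(dw)\int G(w,v)\,\nu(dv).\tag9$$

(a) Put $g=G(u,v)$, and $y(w)=\nu[w,u]+g\,\nu[v,w]$ for $w\in[v,u]$. By (9) and the monotonicity of $G$, we have $\nu(dw)\ge y(w)\phi(dw)$. Since $y\ge g\,\nu[v,u]$, integration gives $g\,\phi[v,u]\le1$. Also $dy\le-(1-g)y\,d\phi$ and $y(u)/y(v)=g$. Hence $g\le e^{-(1-g)\phi[v,u]}\le e^{1-\phi[v,u]}$.

(b, c) Put a particle of velocity $w$ in front of the sequence. Suppose that it is killed by time $t$, or that it is alive and the next living particle has smaller velocity. In either case a word of $\mathcal K_t(w,w)$ separates it from a particle of velocity less than $w$. This has probability at most $F(w)M(w)$, which proves (b).

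The added particle does not affect the others while it lives, so the same bound gives $\nu[0,w]\le F(w)M(w)$. By (9), $\nu(dw)\ge\nu[w,1]\phi(dw)$, so $\nu[0,w]\ge1-e^{-\phi(w)}$. Therefore $\phi'=Mf\ge(1-e^{-\phi})f/F$, which is (c). ∎

**Lemma 5.**

(a) $\phi_T(1)\le3\log T$ and $\mathcal N_T[e^{\phi_t[b,\sigma']/2}]\le C\log T$.

(b) $\mathcal N_T[\mathbf 1\{\phi_t(b)\le x\}]\le x\,\phi_T(1)$ for all $x>0$.

(c) $\mathcal N_T[\sigma'-b]\le2\log\log T$.

*Proof.* (a) For $k\ge1$, let $\pi_{n,k}$ be the probability that a circle of $n$ particles has exactly $k$ alive at some time up to $T$. On this event some arc of at least $n/k-1$ particles is a word with $\tau\le T$. Lemma 1 gives $\pi_{n,k}\le2n^2e^{-(n/k-1)/(C_1T)}$. Splitting at $n=(kT)^2$, we get
$$\sum_n\pi_{n,k}/n\le3\log(kT).$$
By (2), the case $k=1$ bounds $\phi_T(1)$.

At most one collision on a circle leaves exactly $k$ particles. Let $(a,b,t)$ be its mark. Select its left particle if $t\le T$ and the remaining velocities, read rightwards, satisfy $b<w_1<\dots<w_k<a$. By (1), the configurations in which particle 1 is selected have weight
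$$K_t(b,w_1)\cdots K_t(w_k,a)\prod_i\mu(dw_i)\,d\mathcal C=\prod_i\phi_t(dw_i)\,d\mathcal N.$$
So (2) gives $\mathcal N_T[\phi_t[b,a]^k]/k!\le3\log(kT)$. Multiply by $2^{-k}$, sum over $k$, and use (3) and Lemma 4(a).

(b) Use (8). Fix $a$ and $\omega\in\mathcal K_T(a,a)$. Then $\tau_{ab}=\zeta(b)/(a-b)$ increases with $b$. If $b^*$ satisfies $\phi_{\tau_{ab^*}}(b^*)\le x$, it follows that $\int_0^{b^*}M_{\tau_{ab}}(b)\mu(db)\le x$. Take the supremum over such $b^*$, and integrate over $\omega$ and $a$.

(c) By (4), $\mathcal N_T[\mathbf 1\{b<w<\sigma'\}]\le\log M_T(w)$. By Jensen's inequality, $\int_0^1\log M_T\le\log\phi_T(1)-\int_0^1\log f$. ∎

Put $\Omega=e^{\phi_t[b,\sigma']}(1+1/\phi_t(b))$. Since $\Omega^{1/4}\le e^{\phi_t[b,\sigma']/2}+1+\phi_t(b)^{-1/2}$, Lemmas 4(c) and 5 give
$$F(\sigma')/F(b)\le\Omega,\qquad \mathcal N_T[\Omega^{1/4}]\le C\log T.\tag{10}$$

## 5. A length scale

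**Constants.** Put $c=1/16$, $\varepsilon=1/100$ and $\eta=10^{-5}$. We choose, in this order:

1. a large absolute integer $\theta\ge100$, with $p=2\theta$ and $D=\theta/20$;
2. a constant $\kappa\ge p$ depending only on $\theta$;
3. $\gamma$, large in terms of $\theta$ and $\kappa$;
4. $T_0$, large in terms of all these, $\mu$ and the gap law.

Set
$$w_0=T_0^{-\eta},\qquad w_*=w_0^2,\qquad \Pi=T_0^\theta,\qquad s(u)=\min(\max(u,w_*),\bar w).$$
Taking $\gamma\ge(20\theta+2)/\eta$ makes $e^2T_0\sup_{[0,w_0]}f\le\Pi^{-20}$. Hence
$$b\le w_0,\ B_t(b)\le e^2T_0\quad\Longrightarrow\quad M_t(b)f(b)\le\Pi^{-20},\ \ \phi_t(b)\le\Pi^{-20}.\tag{11}$$
By (H) and (10),
$$s(\sigma')/s(b)\le\Omega^{1/\gamma}.\tag{12}$$

Let $Y=(\sigma'-b)/s(\sigma')$. If $\sigma'\le\bar w$, then $Y\le1-b/\sigma'\le\min(1,\gamma^{-1}\log\Omega)$. So in all cases
$$Y^p\le4\gamma^{-1}\Omega^{1/4}+\bar w^{-p}(\sigma'-b)\qquad\text{and}\qquad Y^p\le\bar w^{-p}w_*^{-1}(\sigma'-b).$$
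Fix $T\ge T_0$, and define
$$\rho=\rho(T)=\kappa\min\big(C_2/\gamma,\ w_*^{-1}(\log T)^{-1/2}\big)^{1/p},\qquad J_t=(\kappa/\rho)^p\,\mathcal N_t[Y^p].$$
By (10) and Lemma 5(c), an absolute constant $C_2$ makes $J_{T^2}\le0.01\log T$. We require $\kappa(C_2/\gamma)^{1/p}\le1/100$. Thus $1/\log T\le\rho\le1/100$.

With $\Lambda_0=\kappa\|x_0\|_p/\bar w$, define
$$R_t=\tfrac32N_t+J_t,\qquad g_t=\max\Big(\log\Lambda_0,\ \sup_{t'\le t}(\log(\rho t')-R_{t'})\Big),\qquad \Lambda_t=e^{R_t+g_t}.$$
This is a Skorokhod reflection: $\Lambda_t\ge\rho t$, the function $g$ grows only when $\Lambda_t=\rho t$, and $e^{g_t}/t$ is nonincreasing.

Let $t_0=T^{1/50}$. By (3), $g_T\ge(0.24-o(1))\log T$, while $g_{t_0}\le0.02\log T$. So
$$g_T-g_{t_0}\ge\tfrac15\log T.\tag{13}$$

Write $\xi^+(u)=\xi(u+)$ for $u<1$, and $\xi^+(1)=|\omega|$. Let $I=\sup_{u\in[0,1]}\xi^+(u)/s(u)$, so that $|\omega|\le I$. Given a mark, put $X=I(\omega')+tY$.

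The definition of $\sigma'$ gives $L'\le\xi'^+(\sigma')+(\sigma'-a)t$. With Lemma 3, this implies
$$(L'+d)/s(\sigma')\le X,\qquad I(\tilde\omega)\le I(\omega)+X.\tag{14}$$

**Lemma 6.** For a suitable $\kappa$, we have $(\mathbb E_tI^p)^{1/p}\le\Lambda_t/p$ for all $t$, and
$$\mathcal N_{T^2}[(1+X/\Lambda_t)^p]\le C\log T.$$

*Proof.* Put $\hat\Lambda=\Lambda/\kappa$ and $m_k=\mathbb E_tI^k$, which is finite by Lemma 1. For a mark, put $\psi=\kappa\|Y\|_p/\rho$. Then $\|tY\|_p\le\psi\hat\Lambda$ and $dR=\int(\frac32+\psi^p)\,d\mathcal N$.

We show by induction on $k\le p$ that $m_k\le A_k\hat\Lambda^k$, where $A_k$ denotes constants depending only on $k$. In (14), $I(\omega)$ and $X$ are independent. We have $X^k\le\frac54I(\omega')^k+A_k(tY)^k$, and the cross terms of $(I+X)^k$ involve only lower moments. So (5) gives
$$dm_k=\int\big(E\,I(\tilde\omega)^k-m_k\big)d\mathcal N\le\int\big(\tfrac54m_k+A_k\hat\Lambda^k(1+\psi^p)\big)d\mathcal N\le\big(\tfrac56m_k+A_k\hat\Lambda^k\big)dR.$$
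Now $m_k(0)\le\hat\Lambda_0^k$, and $\hat\Lambda^ke^{-R}$ is nondecreasing. Gronwall's inequality gives $m_k\le(1+6A_k)\hat\Lambda^k$, completing the induction.

A large $\kappa$ now gives the first claim. It also gives $\|X/\Lambda_t\|_p\le(1+\psi)/p$, so $E(1+X/\Lambda_t)^p\le e^2(1+\psi^p)$. Integrating against $\mathcal N$ proves the second claim. ∎

## 6. The induction step

By Lemma 4(b), it suffices to keep $B_t(v)$ bounded for some $v>0$. By (4) and (6), the growth of $B_t(v)$ comes mostly from words with $L_v$ of order $t$. We show that such words become polynomially rare, because the pieces added to them are too short to keep up with $t$.

Put $\delta_t=t^{-\varepsilon}$ and $\ell_t=t^{1-\varepsilon}$. Call $(y,T)$ *clean* if
$$\mathbb P_t(L_y\ge\ell_t/2)\le(T_0/t)^D\ \ (1\le t\le T),\qquad \log B_T(y)\le\log T_0+1-1/\log T.$$

Call a mark *wide* if $d>\ell_t$. The word inside its triangle has $L_b=d$. So for $t'\ge t_0$, the wide marks with $b\le v$ and $t\in[t'/2,t']$ have $\mathcal N$-mass at most
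$$Z_{t'}^2\,\mathbb P_{t'}(L_v\ge\ell_{t'}/2)\le t'^2\,\mathbb P_{t'}(L_v\ge\ell_{t'}/2).\tag{15}$$

**Proposition 7.** Let $T\ge T_0$, $y\le w_0$ and $y'=(1-3\rho)y\ge w_*$. If $(y,T)$ is clean, then so is $(y',T^2)$.

*Proof.* We work with $t\in[t_0,T^2]$. Put $r=\rho y$, $z=y-2r$ and $\beta=t_0^{-\varepsilon/2}$. Then $\delta_t\le\beta^2$. Also $\beta\log T=o(r)$, because $\beta=T^{-10\eta}$ and $r\ge T^{-2\eta}/\log T$.

### Step 1: a Lyapunov functional

Define
$$z_t=\sup\{v\in[0,z]:B_t(v)\le e^2T_0\},\qquad \chi_t(v)=\exp\big(-(v-z_t+\beta)_+/\delta_t\big),$$
with $\sup\emptyset=0$. The function $z_t$ is nonincreasing and left-continuous, and it equals $z$ for $t\le T$. The cutoff $\chi$ is nonincreasing in both $t$ and $v$.

Let $\lambda_t=\rho t$ for $t\le T$, and $\lambda_t=\ell_t/2$ for $t>T$. Then $\lambda_t\le\Lambda_t$. Put
$$h_t(x)=\max\big(\min(x/\lambda_t,1),\ x/\Lambda_t\big).$$
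The function $h_t$ is nondecreasing and $h_t(x)/x$ is nonincreasing, so $h_t$ is subadditive.

For $t\le T$, the product $e^{g_t}h_t(x)$ is nonincreasing in $t$. Indeed:

- while $x\ge\Lambda_t$, it equals $xe^{-R_t}$;
- while $\rho t<x<\Lambda_t$, it is constant;
- afterwards it equals $xe^{g_t}/(\rho t)$.

At time $T$, $h_t(x)$ jumps by a factor of at most $2T^\varepsilon$. After that it is nonincreasing in $t$.

Dropping the subscript $t$, define
$$V_v=e^{c\phi(\sigma_v)}\Big[s(\sigma_v)\,h\big(L_v/s(\sigma_v)\big)\Big]^\theta,\qquad \mathcal V=\int_0^1\chi(v)\,\mathbb EV_v\,dv,$$
$$U(v)=\mathbb E\big[e^{c\phi(\sigma_v)}h(L_v)^\theta\big].$$
The function $U$ is nondecreasing. Since $w_*\le s\le1$,
$$w_*^\theta\,e^{c\phi(\sigma_v)}h(L_v)^\theta\le V_v\le e^{c\phi(\sigma_v)}h(L_v)^\theta.\tag{16}$$
Since $h(L_v)\le1+I/\Lambda$, Hölder's inequality and Lemmas 4(a) and 6 give, for every event $A$,
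$$\mathbb E\big[e^{c\phi(\sigma_v)}h(L_v)^\theta;A\big]\le Ce^{c\phi(v)}\,\mathbb P(A)^{1/4}.\tag{17}$$

### Step 2: the effect of one mark

Let $\mathcal E$ be the set of marks with $b\le z+r$ and $B_t(b)\le e^2T_0$. Put
$$\Xi=\Omega^{1/8}(1+X/\Lambda)^\theta,\qquad \mathcal A=1+E\Xi+\Pi^3\,\mathbf 1_{\mathcal E}\,e^{c\phi(a)}\big(1+t^{\varepsilon\theta}\mathbf 1\{\text{wide},\,t\le T\}\big).$$
We claim that every mark satisfies
$$\int_0^1\chi(v)\,EV_v(\tilde\omega)\,dv\le\mathcal A\mathcal V+\Pi^2\,\mathbf 1_{\mathcal E}\,\chi(b)e^{c\phi(a)}h(d)^\theta+T^{-3\theta}.\tag{18}$$

If $v>z_t-\beta/2$, then $\chi(v)\le e^{-1/(2\beta)}$, while $EV_v(\tilde\omega)\le T^2$ by Lemmas 5(a) and 6. These $v$ account for the last term of (18).

Now let $v\le z_t-\beta/2$. By Lemma 3, the event $\{\sigma_v<b\}$ contributes at most $\mathbb EV_v$. It remains to treat $\{\sigma_v>b\}$. Call the mark *far* if $t\le T$ and $b>z+r$, or if $t>T$ and $b>v+\delta_t$.

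**Far marks.** Put $x=L_v/s(\sigma_v)$. By (6), $x\ge tr/y$ when $t\le T$, and $x\ge\ell_t$ when $t>T$. So $x\ge\lambda_t$, and hence $h(x+X)\le h(x)(1+X/\Lambda)$. Since $\theta/\gamma\le1/16$, Lemma 3, (12) and (14) give $V_v(\tilde\omega)\le V_v(\omega)\,\Xi$. As $\Xi$ is independent of $\omega$, the contribution is at most $\mathbb EV_v\cdot E\Xi$.

**Other marks.** These lie in $\mathcal E$. We first show that they satisfy
$$U(a)\le\Pi\,e^{c\phi(a)}\,h(d\vee\ell_t)^\theta.\tag{19}$$
There are three cases.

- If $t>T$, then $h(\ell_t)\ge1$, and (17) suffices.
- If $t\le T$ and $a>y$, then $d\ge rt$. So $h(d)\ge y\ge w_*$, and (17) suffices.
- If $t\le T$ and $a\le y$, split according to whether $L_a<\ell_t$. Cleanness, Lemma 4(a) and (17) give $U(a)\le Ce^{c\phi(a)}\big(h(\ell_t)^\theta+(T_0/t)^{D/4}\big)$. Now use $h(\ell_t)\ge t^{-\varepsilon}$ and $D/4\ge\varepsilon\theta$.

Put $k_v=\mathbb E[e^{c\phi(\sigma_v)};\sigma_v>b]$. By (11) and Lemma 4(a), $k_v\le C$. By Lemma 3, (16) and the subadditivity of $h$,
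$$E[V_v(\tilde\omega);\sigma_v>b]\le C3^\theta\Big(e^{c\phi(a)}U(v)+k_v\big(e^{c\phi(a)}h(d)^\theta+U(a)\big)\Big).$$
We bound the term containing $k_v$ as follows.

- If $b\le v+\delta_t$ and the mark is wide, it is at most $C\Pi e^{c\phi(a)}h(d)^\theta$, by (19). Also $\chi(v)\le e\chi(b)$.
- If $b\le v+\delta_t$ and the mark is not wide, then $a\le v+2\delta_t$. The term is at most $Ce^{c\phi(a)}h(d)^\theta+CU(v+2\delta_t)$. Here $\chi(v)\le e\chi(b)$ and $\chi(v)\le e^2\chi(v+2\delta_t)$.
- If $b>v+\delta_t$, then $t\le T$, and (6) gives $k_v\le U(v)/h(\ell_t)^\theta$. By (19) and $d\le t$, the term is at most $2\Pi e^{c\phi(a)}U(v)\big(1+t^{\varepsilon\theta}\mathbf 1\{\text{wide}\}\big)$.

Integrate over $v$, using $\int\chi U\le\Pi\mathcal V$ from (16). This proves (18).

Let $H_t$ be the integral of $\mathcal A$ against $\mathcal N$ over the marks with times in $[t_0,t]$. We claim that
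$$H_{T^2}\le C_0\log T,\tag{20}$$
with $C_0$ absolute, and in particular independent of $\theta$.

Since $\Xi\le\Omega^{1/4}+(1+X/\Lambda)^p$, the first two terms of $\mathcal A$ are covered by (3), (10) and Lemma 6. For the third term, we have the following bounds over times in $[t_0,T^2]$:

- $\mathcal N(\mathcal E)\le6\Pi^{-20}\log T$, by (11) and Lemma 5(b);
- $\int_{\mathcal E}e^{4c\phi(a)}d\mathcal N\le C\log T$, by (11) and Lemma 5(a);
- $\int_{\mathcal E}(1+t^{\varepsilon\theta}\mathbf 1\{\text{wide},t\le T\})^2d\mathcal N\le\Pi\log T$, by cleanness and (15) summed dyadically, since $D\ge2\varepsilon\theta+3$.

Hölder's inequality with exponents $4,4,2$ bounds the contribution of the third term by $C\Pi^{3-5+1/2}\log T$. This proves (20).

### Step 3: decay of the functional

Put
$$\Gamma_t=(2T^\varepsilon)^{-\theta\mathbf 1\{t>T\}}\exp\big(\theta(g_{t\wedge T}-g_{t_0})-c\phi_t(1)-H_t\big)\le T^\theta.$$
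Fix a word and a velocity $v$. Define the continuous nondecreasing function
$$\Sigma_t=\int_v^1\mathbf 1\{\tau<\tau_{av}\le t\}\,M_{\tau_{av}}(a)\,\mu(da).$$
It measures the velocities that $\sigma_v$ has passed. Since $M_t$ is nondecreasing in $t$, the function $\Sigma_t-\phi_t(\sigma_v,1]$ is nonincreasing.

Let $\Psi_t=\Gamma_t\chi_t(v)V_v$. The map $s\mapsto s\,h(L/s)$ is nondecreasing, and $\sigma_v$ is nonincreasing in $t$. Together with Step 1, this shows that $\Psi_te^{H_t+c\Sigma_t}$ is nonincreasing for $t\ge\tau\vee t_0$. Hence
$$\Psi_{t_1}+\int_{\tau\vee t_0}^{t_1}\Psi_t\,(dH_t+c\,d\Sigma_t)\le\Psi_{\tau\vee t_0}.$$

Integrate this against $W(d\omega)\,dv$ over $\{\tau\le t_1\}$. On the right we use (5). For the $d\Sigma$ term we use (7) with $b=v$: at time $\tau_{ab}$ we have $\sigma_b=a$ and $L_b\ge d$, so (16) applies. With all integrals taken over times in $[t_0,t_1]$, we get
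$$\Gamma_{t_1}Z_{t_1}\mathcal V_{t_1}+\int\Gamma Z\Big(\mathcal A\mathcal V+\frac{c\,w_*^\theta\,\chi(b)e^{c\phi(a)}h(d)^\theta}{M(b)f(b)}\Big)d\mathcal N$$
$$\le\Gamma_{t_0}Z_{t_0}\mathcal V_{t_0}+\int\Gamma Z\int_0^1\chi(v)EV_v(\tilde\omega)\,dv\,d\mathcal N.$$
The right side is finite. On $\mathcal E$, (11) gives $cw_*^\theta/(M(b)f(b))\ge\Pi^2$. So the first two terms of (18) are absorbed by the left side.

The last term of (18) contributes at most $1$, and $\Gamma_{t_0}Z_{t_0}\mathcal V_{t_0}\le CZ_{t_0}\le T$ by (17). Thus $\Gamma_t\mathcal V_t\le2T$. By (13), (20) and Lemma 5(a),
$$\mathcal V_t\le2^{\theta+1}T^{C_0+2-0.19\theta}\qquad(T<t\le T^2).$$

Fix $\theta\ge20(C_0+3)$. Let $T<t\le T^2$ and $0\le v\le z_t-2\beta$. Then $\chi_t=1$ on $[v,v+\beta]$, so
$$\mathbb P_t(L_v\ge\ell_t/2)\le U_t(v)\le\beta^{-1}w_*^{-\theta}\mathcal V_t\le T^{-\theta/10}\le t^{-D}.\tag{21}$$

### Step 4: $z_t$ moves by less than $r$

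For $0\le v\le z-4\beta$, let $t_v\ge T$ be the last time up to $T^2$ at which $z_t\ge v+3\beta$. On $(T,t_v]$, the bound (21) holds at the velocity $v+\beta$. By (4),
$$d\log B_t(v)=\int\mathbb P_t(\sigma_v>b)\,d\mathcal N.$$
We split the marks with times in $(T,t_v]$ into three classes.

- Marks with $b>v+\delta_t$ contribute at most $T^{-D}N_{T^2}$, by (6) and (21).
- Wide marks with $b\le v+\delta_t$ contribute at most $2T^{2-D}$, by (15) and (21).
- The remaining marks have $a\le v+\beta$ and $a-b\le T^{-\varepsilon}$. Both $K_t(b,a)$ and the total weight of the words inside the triangle are at most $B_{t_v}(v+\beta)\le e^2T_0$. So these marks contribute at most $(e^2T_0)^2T^{-\varepsilon}\sup_{[0,w_0]}f\le T^{-\varepsilon}$.

Therefore
$$\log B_{t_v}(v)\le\log B_T(y)+2T^{-\varepsilon}\le\log T_0+1-1/\log T^2.\tag{22}$$

Suppose $t_{v-4\beta}<T^2$. Then $B_t(v)>e^2T_0$ just after that time. Since $d\log B\le dN$, (22) gives $N_{t_{v-4\beta}}-N_{t_v}\ge1$.

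Recall that $y'=z-r$. If $t_{y'}<T^2$, we can apply this at $v=z-4\beta,\ z-8\beta,\dots$ and obtain $N_{T^2}\ge r/(4\beta)-3$. This contradicts (3), since $\beta\log T=o(r)$.

So $t_{y'}=T^2$. Now (21), (22) and the cleanness of $(y,T)$ show that $(y',T^2)$ is clean. ∎

## 7. Proof of Theorem 1

The pair $(w_0,T_0)$ is clean, because $B_{T_0}\le Z_{T_0}\le T_0$. Put
$$T_j=T_0^{2^j},\qquad y_0=w_0,\qquad y_{j+1}=(1-3\rho(T_j))\,y_j.$$
We have $\rho(T_j)\le\min\big(1/100,\ \kappa(2^{-j/2}/w_*)^{1/p}\big)$. Splitting the sum at $j=2\log_2(1/w_*)$ gives
$$\sum_j\rho(T_j)\le0.03\log(1/w_*)+O_\theta(1).$$
Hence, for large $T_0$ and all $j$,
$$y_j\ge w_0\exp\Big(-4\sum_i\rho(T_i)\Big)\ge w_0w_*^{1/2}=w_*.$$

By Proposition 7, every pair $(y_j,T_j)$ is clean. So $B_t(w_*)\le eT_0$ for all $t$. By Lemma 4(b), a first particle with velocity $w\le w_*$ survives forever with probability at least $1-eT_0F(w)$, which is positive by (11). This proves $v_c<v_{\max}$.

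For the second statement we use an ergodic argument as in [3]. By reflection, a particle with velocity near $1$ survives the particles on its left with positive probability. Suppose $v_c\le v_{\min}$. Then it also survives those on its right with positive probability, and the two sides are independent.

In the two-sided system, ergodicity then gives a positive density of survivors with velocities in each of two disjoint intervals near $1$. Some survivor would start to the left of a slower survivor, which is impossible. ∎

## 8. Proof of Theorem 2

Give each particle an independent type $J\ge1$ with $\mathbb P(J>k)=(3/4)^k$, and a velocity uniform on $[0,\eta_J]$. We choose $1=\eta_1>\eta_2>\cdots$ inductively. The resulting density is at least $1/4$ on $(0,1)$.

In *system $k$*, the particles of type greater than $k$ are made static. Let $p_k\le(3/4)^k$ be the probability that particle $0$ of the two-sided system $k$ is static and never annihilated. Then $p_0=1$.

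Suppose $p_k>0$. By ergodicity, every moving particle of the two-sided system $k$ dies. The same holds for a moving first particle of the one-sided system. To see this, condition on particle $0$ being a static survivor of the two-sided system. This event is independent of particles $1,2,\dots$, and on it they evolve as if alone. So, evolving alone, they almost surely contain a static survivor, and no surviving particle can pass through it.

Choose $t_k$ so that, in both versions of system $k$, particle $0$ is moving and alive at time $t_k$ with probability at most $p_k/8$. Its state at time $t_k$ depends on finitely many particles, and almost surely involves no ties. So we can choose $\eta_{k+1}$ small enough that, outside an event of probability $p_k/8$, giving the static particles any velocities in $[0,\eta_{k+1}]$ leaves this state unchanged. For $k=0$, take $t_0=0$ and $\eta_1=1$.

In the two-sided system $k+1$ at time $t_k$, we then have
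$$\mathbb P(0\text{ is static and alive})-\mathbb P(0\text{ is moving and alive})\ge(\tfrac34-\tfrac14)p_k-\tfrac14p_k>0.$$
Each static particle that dies later takes a distinct moving particle with it. By mass transport, $p_{k+1}$ is at least this difference. So the induction continues.

In the true one-sided system, the first particle is alive at time $t_k$ with probability at most $(3/4)^k+p_k/4$, which tends to $0$. So it dies almost surely. Finally, if particle $i$ survives, then it also survives as the first particle of the system $\{i,i+1,\dots\}$. Hence almost surely every particle dies. ∎
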